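\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathbb V}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Kb}{\mathbf K}
\newcommand{\Rb}{\mathbf R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\epsilon}

\title{Sharp critical asymptotics and hyperscaling for long-range\\
$O(n)$ models near the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $n$-component $|\varphi|^4$ model ($n\ge1$) and the weakly
self-avoiding walk ($n=0$) on $\Z^d$, $d=1,2,3$, with kinetic term
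$(-\Delta)^{\alpha/2}$ and with $\ep=2\alpha-d$ small. For $\ep>0$ and every weak
coupling $g$, we prove that the susceptibility and the singular part of the
specific heat are asymptotic to constant multiples of $t^{-\gamma}$ and
$t^{-\alpha_H}$, where $t$ is the distance to the critical point. The exponents do
not depend on $g$, they obey the hyperscaling relation
$\alpha_H=2-d\gamma/\alpha$, and we compute them to order $\ep^2$. In the
borderline case $n=4$, the specific heat is bounded and has a cusp. We also prove
formulas for both quantities which hold uniformly in $t$, $g$ and $\ep$, for either
sign of $\ep$. These describe the crossover from mean-field behaviour, and include
the logarithmic corrections at the upper critical dimension. The proof uses a
renormalisation group map which is smooth on a single Banach space down to zero
coupling, so that the centre manifold theorem applies to it.
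\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

For $O(n)$ models with interaction of order $r^{-(d+\alpha)}$ at distance $r$,
mean-field theory is expected to fail once $\ep=2\alpha-d$ is positive. Fisher, Ma
and Nickel \cite{FMN} predicted that the susceptibility then diverges with an
anomalous exponent $\gamma$, and they computed $\gamma$ formally to order $\ep^2$.
Later perturbative work is described in \cite{BGHS}.

Rigorous work began with the construction of non-Gaussian renormalisation group
fixed points and trajectories \cite{BDH,BMS,Abd,MS}. Critical exponents for the
lattice models were first studied by Slade \cite{Slade}. For small $\ep>0$, and for
$g$ within a factor $1\pm\frac1{64}$ of a particular value of order $\ep$, he proved
that
\begin{equation}\label{e:slade}
 C^{-1}t^{-(1+\frac{n+2}{n+8}\frac\ep\alpha-C\ep^2)}\le\chi(g,\nu_c+t)\le
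 Ct^{-(1+\frac{n+2}{n+8}\frac\ep\alpha+C\ep^2)}.
\end{equation}
He obtained similar bounds on the specific heat for $1\le n<4$, boundedness for
$n>4$, and the upper bound $Ct^{-C\ep^2}$ for $n=4$. Under the same hypotheses,
Lohmann, Slade and Wallace \cite{LSW} determined the decay of the critical two-point
function.

The two sides of \eqref{e:slade} differ by a power of $t$. These results therefore
leave open whether the exponents exist, whether they are independent of $g$, whether
they satisfy hyperscaling, and whether the specific heat diverges for $n=4$. Exact
anomalous exponents have been constructed for hierarchical models \cite{BlS,CE,ACG}
and for a fermionic analogue \cite{GMRS}. For the nearest-neighbour models in
dimension four, where the fixed point is Gaussian, asymptotic formulas are proved in
\cite{BBS1,BBS2}; see also \cite{Park} for long-range models in dimensions $d\ge4$.

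We answer these four questions. We also remove the lower bound on $g$, and obtain
estimates which are uniform as $\ep$ passes through zero. The case $\ep=0$ is one of
the open problems listed in \cite{Slade}.

\subsection{The models}

Let $d\in\{1,2,3\}$ and $\alpha=\frac12(d+\ep)$. Let
$\lambda(k)=4\sum_i\sin^2(k_i/2)$. The operator $(-\Delta)^{\alpha/2}$, on $\Z^d$
or on the torus $\Z^d/M\Z^d$, is the Fourier multiplier $\lambda^{\alpha/2}$. Let
$g>0$ and $\nu\in\R$.

For $n\ge1$, the $|\varphi|^4$ model is the probability measure on fields
$\varphi:\Z^d/M\Z^d\to\R^n$ with density proportional to
\[
 \exp\Big(-\sum_x\big[\tfrac14g|\varphi_x|^4+\tfrac12\nu|\varphi_x|^2
 +\tfrac12\varphi_x\cdot((-\Delta)^{\alpha/2}\varphi)_x\big]\Big).
\]
Let $\chi_M=\sum_x\langle\varphi^1_0\varphi^1_x\rangle$, and let $p_M$ be $M^{-d}$
times the logarithm of the partition function. As in \cite{Slade}, the
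\emph{susceptibility} $\chi$ and the \emph{pressure} $p$ are the limits of these
along $M=L^N$, for a fixed large integer $L$. The \emph{specific heat} is
$c_H=\partial^2p/\partial\nu^2$. Existence of the limits and derivatives is part of
our results.

For $n=0$, let $I_T$ be the self-intersection local time, up to time $T$, of the
Markov chain on $\Z^d$ with generator $-(-\Delta)^{\alpha/2}$. The susceptibility of
the weakly self-avoiding walk is
$\chi(g,\nu)=\int_0^\infty E_0(e^{-gI_T})e^{-\nu T}dT$.

\subsection{Main results}

Fix $d$, $n$, and a sufficiently large $L$. The following theorems hold for all
\[
 0<g\le\delta_*,\qquad|\ep|\le\delta_*,
\]
where $\delta_*>0$ depends only on $d,n,L$. No relation between $g$ and $\ep$ is
assumed. For each such pair there is a \emph{critical point} $\nu_c$, such that
$\chi$ is finite and decreasing on $(\nu_c,\nu_c+\frac12]$ and diverges as
$\nu\downarrow\nu_c$. We write $\nu=\nu_c+t$. With $\Psi$ the digamma function, let
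\[
 \kappa=\frac{2}{(4\pi)^{d/2}\Gamma(d/2)},\qquad
 \mathcal A_d=\Psi(1)-2\Psi(d/4)+\Psi(d/2).
\]
Since $\Psi$ is increasing, $\mathcal A_d>0$.

\begin{theorem}\label{t:chi}
Let $n\ge0$ and $\ep>0$. There is a number
\begin{equation}\label{e:theta}
 \theta=\frac{n+2}{n+8}+\frac{(n+2)(7n+20)}{(n+8)^3}\,\mathcal A_d\,\ep+O(\ep^2),
\end{equation}
independent of $g$, and there are $A_\chi,c>0$, such that as $t\downarrow0$,
\[
 \chi(g,\nu_c+t)=A_\chi t^{-\gamma}(1+O(t^c)),\qquad
 \frac1\gamma=1-\frac{\theta\ep}{\alpha}.
\]
\end{theorem}

\begin{theorem}\label{t:cH}
Let $n\ge1$ and $\ep>0$. There are $c_H^*$, $A_H\ne0$ and $c>0$ such that as
$t\downarrow0$,
\[
 c_H(g,\nu_c+t)=c_H^*+A_Ht^{-\alpha_H}(1+O(t^c)),\qquad
 \alpha_H=2-\frac{d\gamma}{\alpha}=\gamma(1-2\theta)\frac\ep\alpha .
\]
For $n\le3$, we have $\alpha_H>0$ and $A_H>0$, and we can take $c_H^*=0$. For
$n\ge4$, we have $\alpha_H<0$ and $A_H<0<c_H^*$. For $n=4$,
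\[
 \alpha_H=-\frac{2\mathcal A_d}{3d}\,\ep^2+O(\ep^3).
\]
For all $n\ge1$, the product $A_HA_\chi^{d/\alpha}$ is independent of $g$.
\end{theorem}

The expansion \eqref{e:theta} agrees with \cite{FMN}. The error terms $O(t^c)$ may
depend on $g$ and $\ep$. The next theorem is uniform in all parameters. For
$\ep\le0$, we set $\theta=\frac{n+2}{n+8}$. Let
\begin{equation}\label{e:X}
 \delta=g^{1/24}+|\ep|^{1/2},\qquad
 \Xc(\xi)=1+(n+8)\kappa g\int_1^\xi r^{\ep-1}dr .
\end{equation}

\begin{theorem}\label{t:unif}
For $0<t\le\frac12$, and with constants depending only on $d,n,L$,
\begin{align}
 t\chi&=(1+O(\delta))\,\Xc(\chi^{1/\alpha})^\theta &&(n\ge0),\label{e:unif1}\\
 g\,c_H&=(1+O(\delta))\,\frac{n}{2(n+8)}\int_1^{\Xc(\chi^{1/\alpha})}u^{-2\theta}du
 +O(\delta)&&(n\ge1).\label{e:unif2}
\end{align}
\end{theorem}

Thus $\chi$ is close to $1/t$ as long as $\Xc$ is close to $1$. For $\ep<0$, the
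function $\Xc$ is bounded, and $\chi$ is of order $1/t$ all the way to the critical
point. For $\ep=0$ we have the following.

\begin{theorem}\label{t:log}
Let $\ep=0$. There are $A_\chi,A_H>0$ such that as $t\downarrow0$,
\[
 \chi\sim A_\chi t^{-1}(\log t^{-1})^{\frac{n+2}{n+8}},\qquad
 c_H\sim A_H\times\begin{cases}(\log t^{-1})^{\frac{4-n}{n+8}}&(1\le n\le3)\\
 \log\log t^{-1}&(n=4)\\ 1&(n>4).\end{cases}
\]
\end{theorem}

We expect Theorems~\ref{t:chi}, \ref{t:cH} and~\ref{t:log} to hold for all $g>0$.
Our method does not reach strong coupling, and it gives no information for
$\nu<\nu_c$.

\subsection{Organisation}

We measure the field in units which make the quartic coupling constant equal to $1$
at every scale. The running parameter is then the variance $\hbar$ of the
fluctuation field, which is the square root of the usual running coupling constant.
At $\hbar=0$ the renormalisation group map is a pure rescaling, and we show that the
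map is smooth up to this point. A single norm suffices, and no perturbative term is
built into the map.

Section~\ref{s:cov} gives a finite-range covariance decomposition. It combines the
method of Bauerschmidt \cite{Bau} with the resolvent formula used in
\cite{Mit,Slade}, and interpolates the result to $\R^d$.

Section~\ref{s:rg} constructs the map. The polymer coordinate, the derivative norms
and the transfer of polynomial terms from small sets to blocks are adapted from
Brydges and Slade \cite{Bry,BS1,BS5}, and the gradient regulator from \cite{BMS}.
The strategy of proving smoothness, and then estimating only the derivative at the
origin, is that of Adams, Koteck\'y and M\"uller \cite{AKM} for gradient models.

In Section~\ref{s:pt} we compute the flow on a centre manifold by comparison with
Feynman diagrams. The non-Gaussian fixed point arises there by bifurcation, as it
does for hierarchical models \cite{BlS,CE}. In Section~\ref{s:flow} we construct the
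flow of the lattice model, tuned as in \cite{BBS1} so that $\chi=m^{-2}$.

The theorems are proved in Sections~\ref{s:unif}--\ref{s:sharp}. A discrete
renormalisation group determines amplitudes only up to log-periodic factors, and we
remove these factors by using two scale ratios, $L$ and $L'=L+1$.

Unless stated otherwise, constants depend on $d,n,L$, but not on $g$, $\ep$, the
mass, the scale or the volume.

\section{Finite-range covariance decomposition}\label{s:cov}

Let $\mathcal C$ be the cone of even positive semi-definite $C^8$ functions on
$\R^d$ which vanish for $|x|_\infty\ge1$, with the $C^8$ norm. Let
$\ell_0<\ell_1<\cdots$ be integers, with $\ell_0$ large and
$\ell_{j+1}/\ell_j\in\{L,L'\}$. For $m^2\in[0,1]$, let $a_j=m^2\ell_j^\alpha$.

\begin{prop}\label{p:cov}
There are $\Gamma_j=\Gamma_j(m^2)\in\mathcal C$, depending on the sequence only
through $\ell_{j-1}$ and $\ell_j$, such that
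\[
 ((-\Delta)^{\alpha/2}+m^2)^{-1}_{0,x}=\sum_{j\ge0}\ell_j^{-(d-\alpha)}\Gamma_j(x/\ell_j)
 \qquad(x\in\Z^d).
\]
For $j\ge1$, and also for $j=0$ after multiplication of the right-hand sides by
$\ell_0^{10}$,
\[
 \|\Gamma_j\|\le C,\qquad
 \|\Gamma_j(m^2)-\Gamma_j(\tilde m^2)\|\le C|a_j-\tilde a_j|^{1/10}.
\]
For $j\ge1$, moreover, $\|\Gamma_j\|\le C(1+a_j)^{-2}$. There are
$\Gamma^{(a)}\in\mathcal C$, for $a\ge0$, such that if $\ell_j=L\ell_{j-1}$ then
\[
 \|\Gamma_j-\Gamma^{(a_j)}\|\le C\ell_j^{-1/10}.
\]
The covariance $\Gamma^*=\Gamma^{(0)}$ is smooth in $\ep$. Its Fourier transform
decays rapidly, and $\sum_{i\in\Z}L^{\alpha i}\hat\Gamma^*(L^ik)=|k|^{-\alpha}$.
\end{prop}

\begin{proof}
We may assume that $\beta=\alpha/2\in[\frac15,\frac45]$. By
\cite[Section~2.1]{Slade},
\[
 \frac1{\lambda^\beta+a}=\int_0^\infty\frac{\rho(s,a)}{\lambda+s}\,ds,\qquad
 \rho(s,a)=\frac{\sin\pi\beta}\pi\frac{s^\beta}{s^{2\beta}+a^2+2as^\beta\cos\pi\beta}.
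\]
We have $0\le\rho\le Cs^\beta(s^\beta+a)^{-2}$ and
$|\partial_a\rho|\le Cs^{-2\beta}$, and hence
\begin{equation}\label{e:rho}
 |\rho(s,a)-\rho(s,\tilde a)|\le C|a-\tilde a|^{1/10}s^{-11\beta/10}.
\end{equation}

Fix an even Schwartz function $F\ge0$ with $\hat F$ supported in
$[-\frac12,\frac12]$ and $\int_0^\infty tF(t)dt=1$. Set
$\mathsf p_t(4\sin^2\frac\omega2)=\sum_{l\in\Z}F(t(\omega-2\pi l))$. By Poisson
summation, $\mathsf p_t$ is a polynomial of degree at most $t/2$. Also,
$\int_0^\infty t\,\mathsf p_t(u)dt=\sum_l(\omega-2\pi l)^{-2}=1/u$. On $[0,1]$, we
have $\mathsf p_t\le C/t$ for $t\le1$, and $\mathsf p_t(u)\le C_p(1+t^2u)^{-p}$ for
$t\ge1$ and every $p$.

For the interpolation we need an even function $\vartheta\ge0$, which is the Fourier
transform of a compactly supported function, such that
\[
 \sum_{l\in\Z^d}\vartheta(k+2\pi l)=1,\qquad\vartheta(k)=1+O(|k|^2),\qquad
 \vartheta(k)\le C(\lambda(k)/|k|^2)^7.
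\]
For $d=1$, let $E$ be the $2\pi$-periodisation of $(\lambda/k^2)^7$. This is a
trigonometric polynomial with $0\le1-E\le C\lambda$. With a real
$f\in C_c^\infty(0,1)$ of unit $L^2$ norm, we can take
$\vartheta=(\lambda/k^2)^7\sum_{i=0}^6(1-E)^i+|\hat f|^2(1-E)^7$. For $d>1$, we take
the product over coordinates.

Define $c_t:\R^d\to\R$ by
\[
 \hat c_t(k)=\vartheta(k)\int_0^\infty\frac{t^2}{4d+s}\,
 \mathsf p_t\Big(\frac{\lambda(k)+s}{4d+s}\Big)\rho(s,m^2)\,ds .
\]
Then $c_t$ is positive semi-definite, it is supported in $|x|_\infty\le t/2+C$, and
$\int_0^\infty c_t\,dt/t$ equals the resolvent on $\Z^d$. With $\ell_{-1}=0$, we set
$\Gamma_j(x)=\ell_j^{d-\alpha}\int_{\ell_{j-1}}^{\ell_j}c_t(\ell_jx)\,dt/t$.

For $t\le1$, we have $\|c_t\|\le Ct$. For $t\ge1$, the Fourier transform of
$t^{d-\alpha}c_t(t\,\cdot)$ is $\int_0^\infty H_t(k,\sigma)\rho(\sigma,a)d\sigma$,
where $a=m^2t^\alpha$ and
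\[
 H_t(k,\sigma)=\frac{\vartheta(k/t)}{4d+\sigma/t^2}\,
 \mathsf p_t\Big(\frac{\lambda(k/t)+\sigma/t^2}{4d+\sigma/t^2}\Big).
\]
The bounds on $\mathsf p_t$ and $\vartheta$ give
\[
 H_t\le C(1+|k|)^{-14}\big[(1+\sigma)^{-2}+t^{-4}\sigma^{-1}\one_{\sigma>t^2}\big].
\]
Since $a\le t^2$, it follows that $\|t^{d-\alpha}c_t(t\,\cdot)\|\le C(1+a)^{-2}$.
H\"older continuity in $a$ follows from \eqref{e:rho}. Integration in $t$ gives the
bounds on $\Gamma_j$; for $j=0$, the rescaling costs at most
$\ell_0^{d-\alpha+8}\le\ell_0^{10}$.

Let $H_\infty=\frac1{4d}F\big(\sqrt{(|k|^2+\sigma)/4d}\,\big)$. Then
$|H_t-H_\infty|\le C/t$. This follows from Taylor's theorem when
$|k|^2+\sigma\le t^{1/2}$, and otherwise each term is $O(1/t)$. By interpolation,
\[
 |H_t-H_\infty|\le Ct^{-1/10}(1+|k|)^{-12}(1+\sigma)^{-9/10},
\]
which is integrable against $(1+|k|)^8\sigma^{-\beta}$. We define $\Gamma^{(a)}$ by
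replacing $H_t$ by $H_\infty$ in $\Gamma_j$. It lies in $\mathcal C$ because it is a
limit of elements of $\mathcal C$. The assertions about $\Gamma^*$ follow from
$\rho(\sigma,0)=\pi^{-1}\sigma^{-\beta}\sin\pi\beta$ and $\int_0^\infty tF(t)dt=1$.
\end{proof}

\section{Nonperturbative analysis}\label{s:rg}

\subsection{Fields and polymers}

For $n\ge1$, let $\Phi=\varphi$ and $\tau=\frac12|\varphi|^2$. For $n=0$, let
$\Phi=(\varphi^1,\varphi^2,\psi,\bar\psi)$, where $\psi,\bar\psi$ anticommute, and
let $\tau=\frac12|\varphi|^2+\psi\bar\psi$. A function of $\Phi$ is \emph{invariant}
if it is $O(n)$ invariant. For $n=0$, this means that it is invariant under $O(2)$
and under $(\psi,\bar\psi)\mapsto(c\psi,c^{-1}\bar\psi)$, and is annihilated by the
supersymmetry
$\sum_x(\psi_x\partial_{\varphi^1_x}+\varphi^1_x\partial_{\bar\psi_x})$. Gaussian
convolution preserves invariance. An invariant polynomial in the field at one point
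is a polynomial in $\tau$. Indeed, for $n=0$ it has the form
$f_0(\frac12|\varphi|^2)+f_1(\frac12|\varphi|^2)\psi\bar\psi$, and supersymmetry
gives $f_1=f_0'$.

Write $\nu=\nu_0+m^2$ with $m^2>0$. On the torus of side $M$, let $Z$ be the
convolution of $Z_0=e^{-\sum_x(g\tau_x^2+\nu_0\tau_x)}$ with the Gaussian
(super)expectation of covariance $((-\Delta)^{\alpha/2}+m^2)^{-1}$. Let $Z(u)$ be
its value at the constant field $(u,0,\dots,0)$. By
\cite[Sections~8.2, 9.2, 11]{Slade},
\begin{equation}\label{e:chiZ}
 \chi_M=m^{-2}+m^{-4}M^{-d}\,\partial_u^2\log Z(u)|_{u=0},\qquad
 p_M(g,\nu)=p_M(0,m^2)+M^{-d}\log Z(0).
\end{equation}
For $n=0$, only the first formula is used. There $\chi_M$ is the susceptibility of
the walk on the torus, and $\chi_{L^N}\to\chi$ for all $\nu$
\cite[Section~11.1]{Slade}.

Let $\V$ be $\R^d$ or a continuum torus of integer side. A \emph{block} is a closed
unit cube with integer corners, and a \emph{polymer} is a finite union of blocks. We
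write $|X|$ for the number of blocks in $X$, and $X\setminus Y$ for the union of the
blocks of $X$ which are not blocks of $Y$. Disjoint polymers are at
$\ell^\infty$ distance at least $1$. For a function $I$ of blocks,
$I^X=\prod_{B\subset X}I(B)$.

\subsection{Norms and regulators}

A \emph{cylinder function} on $X$ is a smooth function $F$ of the values of $\Phi$
at finitely many points of $X$. Let $F_p(\varphi)$ be its $p$th derivative at the
boson field $\varphi\in C^2$, with $\psi=\bar\psi=0$. This is a linear functional on
test functions $f$ of $p$ points and $p$ component labels. We give it the norm dual
to
\[
 \|f\|=\max_{\text{labels}}\ \max_{|a_1|,\dots,|a_p|\le2}\ \sup_{X^p}
 |\partial^{a_1}_{x_1}\cdots\partial^{a_p}_{x_p}f|,
\]
and we set $\|F\|_{\varphi,h}=\sum_{p\ge0}\frac{h^p}{p!}\|F_p(\varphi)\|$. This
seminorm does not increase when $X$ is enlarged. It is submultiplicative, by the
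Leibniz rule and the inequality $\|F_p\otimes G_q\|\le\|F_p\|\|G_q\|$.

Let $\mathsf m_B(\varphi)=\min_B|\varphi|$ and
$\mathsf g_B(\varphi)=\max_{1\le|a|\le2}\max_B|\partial^a\varphi|$. The $C^2(B)$
norm obeys $\|\varphi\|_B\le C(\mathsf m_B+\mathsf g_B)$. For $t>0$, define
\[
 G_t(X,\varphi)=\prod_{B\subset X}e^{-t^{-1}\mathsf m_B(\varphi)^2+t\,\mathsf g_B(\varphi)^2},
 \qquad\|F\|_{X,t}=\sup_\varphi\frac{\|F\|_{\varphi,1/t}}{G_t(X,\varphi)} .
\]
Let $\Nc_t(X)$ be the completion of the space of cylinder functions of finite norm.
The norms decrease with $t$. They are submultiplicative over polymers which have no
block in common. For $t<t'$, with constants depending only on $t,t',d$,
\begin{equation}\label{e:G}
 G_t(X,\varphi)\le G_{t'}(X,\varphi)e^{-c\sum_{B\subset X}\|\varphi\|_B^2},\qquad
 G_t(X,\varphi+\zeta)\le G_{t'}(X,\varphi)e^{C\sum_{B\subset X}\|\zeta\|_B^2}.
\end{equation}

For functions of two fields $(\Phi,\zeta)$, and for small $r>0$, we similarly define
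$\Nc_{2,r}(X)$ by the norm
\[
 \sup_{\varphi,\zeta}\ G_2(X,\varphi)^{-1}e^{-r^{-2}\sum_{B\subset X}\|\zeta\|_B^2}
 \sum_{p,k\ge0}\frac{2^{-p}r^k}{p!\,k!}\|F_{p,k}(\varphi,\zeta)\|.
\]
Let $F^\sharp(\Phi,\zeta)=F(\Phi+\zeta)$, let $\E_\Sigma$ be the Gaussian
(super)expectation over $\zeta$ with covariance $\Sigma$ (periodised on a torus), and
let $(S_zF)(\Phi)=F(z\Phi(\cdot/L))$. These operations are defined on cylinder
functions, and they extend by continuity. Derivatives in $\Sigma$ are taken along
segments in the convex set $\mathcal C$.

\begin{lemma}\label{l:norm}
Let $L$ be large and $r$ small.

(i) For a probability measure $\pi$ on $B$, and for complex $|\lambda-1|\le\frac14$
and $|\mu|\le1$, the function $I_\pi=e^{-\int(\lambda\tau^2+\mu\tau)d\pi}$ is bounded
in $\Nc_t(B)$ for each $t$, and is analytic in $(\lambda,\mu)$. If $\pi,\pi'$ can be
coupled within distance $\eta$, then $\|I_\pi-I_{\pi'}\|_{B,t}\le C\eta$.

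(ii) For $\frac12\le L^{d/4}z\le2$, the operator $S_z:\Nc_2(LU)\to\Nc_1(U)$ has norm
at most $1$. It is smooth in $z$, with derivatives bounded uniformly in $U$.

(iii) The map $\sharp:\Nc_1(X)\to\Nc_{2,r}(X)$ has norm at most $1$, and
$I_\pi^\sharp-I_\pi$ has norm at most $Cr$ in $\Nc_{2,r}(B)$.

(iv) For $\Sigma\in\mathcal C$ with $\|\Sigma\|\le cr^2$, the operator
$\E_\Sigma:\Nc_{2,r}(X)\to\Nc_2(X)$ has norm at most $2^{|X|}$. It is smooth in
$\Sigma$, with $l$th derivative bounded by $C_{l,r}2^{|X|}$. On the torus of side
$1$, this holds for every even positive semi-definite $\Sigma$ with
$\|\Sigma\|\le cr^2$.
\end{lemma}

\begin{proof}
(i) First let $\pi$ have finite support, and write $I_\pi=e^{-V_\pi}$. After
subtraction of its value at $\varphi$, the polynomial $V_\pi$ has seminorm at most
$C_h\int(1+|\varphi|^3)d\pi$. By submultiplicativity,
\begin{equation}\label{e:stab}
 \|I_\pi\|_{\varphi,h}\le C_he^{-\frac18\int|\varphi|^4d\pi}
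 \le C_he^{-\frac18\mathsf m_B(\varphi)^4}.
\end{equation}
The right-hand side, multiplied by any polynomial in $\|\varphi\|_B$, is $O(G_t)$.
Also, $\|V_\pi-V_{\pi'}\|_{\varphi,h}\le C_h\eta(1+\|\varphi\|_B)^4$. Linear
interpolation between $\pi$ and $\pi'$ gives the last assertion. This defines
$I_\pi$ for general $\pi$ as a limit. Analyticity follows by differentiation.

(ii) Let $\varphi_L=z\varphi(\cdot/L)$. Then
$\|(S_zF)_p(\varphi)\|\le z^p\|F_p(\varphi_L)\|$. For a block $b\subset LB$,
\begin{equation}\label{e:scale}
 \mathsf m_b(\varphi_L)\ge z\,\mathsf m_B(\varphi),\qquad
 \mathsf g_b(\varphi_L)\le zL^{-1}\mathsf g_B(\varphi).
\end{equation}
Since $d<4$, the number $L^dz^2$ is large and $L^{d-2}z^2$ is small. Hence
$G_4(LU,\varphi_L)\le G_1(U,\varphi)$, and $S_z:\Nc_4(LU)\to\Nc_1(U)$ has norm at
most $1$. Next, $z\partial_zS_z=S_z\mathsf N$, where
$(\mathsf NF)_p(\varphi)=pF_p(\varphi)+F_{p+1}(\varphi)(\varphi\otimes\cdot)$. By
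\eqref{e:G}, $\mathsf N:\Nc_t\to\Nc_{t'}$ is bounded for $t<t'$, uniformly in the
polymer. So each power of $\mathsf N$ is bounded from $\Nc_2$ to $\Nc_4$.

(iii) The first assertion follows from the binomial theorem and \eqref{e:G}. For the
second, we integrate $\frac d{ds}I_\pi(\Phi+s\zeta)$ over $s\in[0,1]$. The
polynomial $\frac d{ds}V_\pi(\Phi+s\zeta)$ has seminorm at most
$C(r+\|\zeta\|_B)(1+\|\varphi\|_B+\|\zeta\|_B)^3$. Now use (i), \eqref{e:G}, and
$(r+x)e^{Cx^2}\le C're^{x^2/r^2}$.

(iv) The blocks can be partitioned into $3^d$ classes of pairwise disjoint blocks.
Within a class, the restrictions of the boson field $\zeta$ are independent. By the
Sobolev inequality, $\|\zeta\|_B^2\le C\|\zeta\|^2_{H^4(B)}$, and the right-hand
side has mean $O(\|\Sigma\|)$. A nonnegative Gaussian quadratic form $q$ with
$\E q\le\frac14$ obeys $\E e^q\le e^{2\E q}$. H\"older's inequality therefore gives
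$\E\exp(r^{-2}\sum_{B\subset X}\|\zeta\|_B^2)\le2^{|X|}$.

For $n=0$, the $k$th moment of the fermion field is a determinant. By Gram's
inequality, it is a test function of norm at most $\|\Sigma\|^{k/2}\le(r/2)^k$. So
for every $n$,
\[
 \|(\E_\Sigma F)_p(\varphi)\|\le\E\sum_k\frac{(r/2)^k}{k!}\|F_{p,k}(\varphi,\zeta)\|,
\]
with the expectation on the right over the boson field. This proves the first bound.
By the heat equation for Gaussian integrals, a derivative in direction $\dot\Sigma$
pairs two further $\zeta$-derivatives of $F$ with the test function
$\frac12\dot\Sigma$. The bounds on derivatives follow from
$(r/2)^k/k!\le C_{l,r}r^{k+2l}/(k+2l)!$.
\end{proof}

\subsection{The renormalisation group map}

Let $I_\mu(B)=e^{-\int_B(\tau^2+\mu\tau)dx}$. Let $\mathcal K(\V)$ be the Banach
space of families of invariant functions $K(X)\in\Nc_1(X)$, indexed by connected
polymers, which are covariant under integer translations and under $x\mapsto-x$, and
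for which
\[
 \|K\|=\sup_XA^{|X|}\|K(X)\|_{X,1}<\infty .
\]
Here $A$ is a large constant. We extend $K$ to all polymers by taking the product
over connected components. On a torus, we set
$I_\mu\circ K=\sum_XI_\mu^{\V\setminus X}K(X)$, where the sum includes
$X=\varnothing$.

A connected polymer is \emph{small} if $|X|\le2^{d+2}$. For small $X$ with centroid
$x_X$, consider the Taylor series in $(u,v)$ of $K(X)/I_0^X$ at the affine field
$\Phi(x)=u+v\cdot(x-x_X)$. Let $\mathsf T_X(u,v)$ be the sum of its monomials of
types $1,u^2,uv,u^4$. For $B\subset X$, define
\[
 J(X,B)=\frac1{|X|}\int_B\mathsf T_X(\Phi(x),\nabla\Phi(x))\,dx,\qquad
 Q(B)=-\sum_{X\supset B\ \text{small}}J(X,B).
\]
The terms of type $uv$ cancel in $Q(B)$, by reflection through the centre of $B$. By
invariance,
\[
 Q(B)=\int_B(q_0+q_2\tau+q_4\tau^2)\,dx,
\]
where the $q_i=q_i(K)$ are bounded linear functionals. We set
\begin{equation}\label{e:mu}
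 z=L^{-d/4}(1+q_4)^{-1/4},\qquad\mu_+=L^{d/2}(1+q_4)^{-1/2}(\mu+q_2).
\end{equation}

\begin{theorem}\label{t:step}
Let $L$ be large, and let $A$ be large depending on $L$. Let $\V$ be $\R^d$ or a
torus whose side is divisible by $L$. There is a map
$(\mu,K,\Sigma)\mapsto K_+\in\mathcal K(\V/L)$, defined on a ball about the origin in
$\R\times\mathcal K(\V)\times\mathcal C$, with the following properties.

(a) On a torus,
$S_z\E_\Sigma(I_\mu\circ K)^\sharp=e^{-q_0|\V|}\,I_{\mu_+}\circ K_+$.

(b) The map is smooth. The radius of the ball and the bounds on the derivatives do
not depend on $\V$.

(c) $K_+(\mu,0,0)=0$, and $\mathcal L=D_KK_+(0,0,0)$ has norm at most $\frac18$.

(d) If $K\in\mathcal K(\V)$ agrees with an element of $\mathcal K(\R^d)$ on all
polymers of diameter at most a quarter of the side of $\V$, then their images are
related in the same way on $\V/L$.
\end{theorem}

\subsection{Proof of Theorem~\ref{t:step}}

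For a polymer $X$, let $\bar X$ be the smallest polymer with $X\subset L\bar X$. If
$X$ is connected, then it is covered by a walk through at most $2|X|$ blocks. Any
$L$ consecutive blocks of the walk contribute at most $2^d$ blocks to $\bar X$.
Thus, for large $L$,
\begin{equation}\label{e:geom}
 |\bar X|\le2^d+\tfrac14|X|,\qquad\text{and}\qquad
 |\bar X|\le\tfrac12|X|\ \text{ if $X$ is not small}.
\end{equation}

\smallskip\noindent\emph{Definition of $K_+$.}
Let $\tilde I(B)=I_\mu(B)e^{-Q(B)}$, and define
\[
 \hat K(X)=\sum_{Y\subset X}(I_\mu^\sharp-\tilde I)^{X\setminus Y}K(Y)^\sharp,\qquad
 \tilde K(X)=\E_\Sigma\hat K(X).
\]
Both factorise over connected components, the second because $\Sigma$ has finite
range. Binomial expansion of $I_\mu^\sharp=\tilde I+(I^\sharp_\mu-\tilde I)$ gives
$\E_\Sigma(I_\mu\circ K)^\sharp=\sum_X\tilde I^{\V\setminus X}\tilde K(X)$.

Let $\tilde J(X,B)=J(X,B)+\one_{X=B}Q(B)$, so that
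\begin{equation}\label{e:cancel}
 \sum_{X\supset B\ \text{small}}\tilde J(X,B)=0 .
\end{equation}
Let $B^\square$ be the union of the small sets containing $B$. We introduce two
kinds of \emph{marked polymer} $\omega$. Each has a connected support $X$, a weight
$k(\omega)$ and a hull $H(\omega)$:
\begin{align*}
 \omega&=(X,B),\ \ X\text{ small},\ B\subset X:
 &k(\omega)&=I_0^X\tilde J(X,B),&H(\omega)&=\overline{B^\square};\\
 \omega&=(X,\bullet):
 &k(\omega)&=\tilde K(X)-\textstyle\sum_Bk(X,B),&H(\omega)&=\bar X.
\end{align*}
The sum over $B$ is absent if $X$ is not small. Define
\begin{equation}\label{e:Kplus}
 K^\flat(U)=e^{q_0L^d|U|}\sum_{\{\omega_i\}}\tilde I^{LU\setminus\cup_iX_i}\prod_ik(\omega_i),
 \qquad K_+(U)=S_zK^\flat(U),
\end{equation}
where the sum is over sets of marked polymers whose supports $X_i$ are disjoint and
whose hulls have union $U$.

Each hull is connected and contains $\bar X_i$, so $K^\flat$ factorises over the
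components of $U$. The weights with a given support $X$ sum to $\tilde K(X)$. By
\eqref{e:mu}, $S_z\tilde I^{LB}=e^{-q_0L^d}I_{\mu_+}(B)$. This proves (a). The
construction respects the symmetries. The function $K_+(U)$ involves $K$ only through
the $q_i$ and the restriction of $K$ to $LU$, and this proves (d).

\smallskip\noindent\emph{Smoothness.}
We allow $(\mu,K)$ to be complex. Let $C_1\ge1$ bound $\|\tilde I(B)\|_{B,2}$, and
let $A_1=4C_1^{L^d}$. We choose $A$ so large that
$\sum_X(4A^{-1}(AA_1)^{1/4})^{|X|}$ converges, where $X$ runs over the connected
polymers containing a given block.

Let $\eta\in(0,1)$. By Lemma~\ref{l:norm}, we can choose $r$, and then the radius of
the ball, so that $\|K\|\le\eta$, $|e^{q_0L^d}|\le2$, and $I^\sharp_\mu-\tilde I$ has
norm at most $\eta/A$ in $\Nc_{2,r}(B)$. For connected $X$, the function $\hat K(X)$
then has norm at most $\eta(2/A)^{|X|}$. By the Cauchy estimates,
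$(\mu,K)\mapsto\hat K$ is analytic in the corresponding weighted supremum norm. By
Lemma~\ref{l:norm}(iv), $\tilde K$ is a smooth function of $(\mu,K,\Sigma)$ in the
norm $\sup_X(A/4)^{|X|}\|\tilde K(X)\|_{X,2}$, and this norm is at most $\eta$.

Now regard $\tilde K$ as an independent variable of norm at most $2\eta$. Then
$\|k(\omega)\|_{X,2}\le C\eta(4/A)^{|X|}$. Also $|H(\omega)|\le2^d+\frac14|X|$ for
both kinds of marked polymer, and $|U|\le\sum_i|H(\omega_i)|$. Therefore
\[
 A^{|U|}\|K^\flat(U)\|_{LU,2}\le2^{-|U|}
 \exp\Big(\sum_{\omega:X\subset LU}(AA_1)^{|H(\omega)|}\|k(\omega)\|_{X,2}\Big)
 \le2^{-|U|}e^{C\eta|U|},
\]
with $C$ independent of $\eta$. This is at most $1$ for small $\eta$. Hence
$K^\flat$ is bounded and analytic in $(\mu,K,\tilde K)$. With
Lemma~\ref{l:norm}(ii), this proves (b) on a smaller ball.

\smallskip\noindent\emph{Contraction.}
If $K=0$ and $\Sigma=0$, then all weights vanish, so $K_+=0$. At $\mu=0$ and
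$\Sigma=0$, the linear part of $\tilde K(X)$ in $K$ is $K(X)$, plus $I_0(B)Q(B)$ if
$X$ is a single block $B$. The terms $(X,B)$ cancel in the linear part of
\eqref{e:Kplus}, by \eqref{e:cancel}, because their hulls do not depend on $X$. Thus,
with $z=L^{-d/4}$,
\[
 (\mathcal LK)(U)=\sum_{X\text{ connected}:\ \bar X=U}S_z\big(I_0^{LU\setminus X}R_X\big),
 \qquad R_X=K(X)-\one_{X\text{ small}}\,I_0^X\sum_{B\subset X}J(X,B).
\]
By \eqref{e:geom}, the sets which are not small contribute at most
$(2C_1)^{L^d|U|}A^{-2|U|}\|K\|$ to the norm. For large $A$, this is at most
$\frac1{16}A^{-|U|}\|K\|$.

Let $X$ be small. In the rest of the proof, constants do not depend on $L$ or $A$.
By \eqref{e:stab}, $\|R_X\|_{X,1}\le C\|K(X)\|_{X,1}$. Since $\int_X(x-x_X)dx=0$, the
Taylor series of $R_X$ at an affine field has no monomial of type $1,u^2,uv,u^4$. Let
$F=S_zR_X$. Then $F_0(0)=0$, and the odd derivatives of $F$ vanish at $0$ by
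invariance.

To estimate $F_2(0)$, we may subtract from the test function $f(\cdot/L)$ its
first-order Taylor polynomial at a point of $X^2$. What remains has norm
$O(L^{-2})\|f\|$ on $X^2$. For $F_4(0)$, we may subtract a constant, and gain
$O(L^{-1})$. Hence
\[
 \sum_{p\le5}\|F_p(0)\|\le C(z^2L^{-2}+z^4L^{-1})\|R_X\|_{X,1}.
\]
For $0\le s\le1$, \eqref{e:scale} gives
\[
 \sum_{p\ge6}\frac1{p!}\|F_p(s\varphi)\|\le z^6\|R_X\|_{X,1}\,
 e^{\frac12\sum_{B\subset U}\mathsf g_B(\varphi)^2}.
\]
Each of $z^2L^{-2}$, $z^4L^{-1}$, $z^6$ is at most $L^{-d-1/2}$. For $p\le5$, we
expand $F_p(\varphi)$ about $0$ with a remainder of order $6-p$, and obtain
\[
 \|F\|_{\varphi,1}\le CL^{-d-1/2}\|K(X)\|_{X,1}
 \big(1+\max_{B\subset U}\|\varphi\|_B\big)^6e^{\frac12\sum_{B\subset U}\mathsf g_B(\varphi)^2}.
\]
The set $X/L$ fills less than half of any block, and $|U|\le2^d$. So, as in
\eqref{e:stab},
$\|S_zI_0^{LU\setminus X}\|_{\varphi,1}\le Ce^{-\frac1{16}\sum_{B\subset U}\mathsf m_B(\varphi)^4}$.
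The product of the last two bounds is at most
$CL^{-d-1/2}A^{-|X|}\|K\|G_1(U,\varphi)$. There are $O(L^d)$ small sets with
$\bar X=U$, and each has $|X|\ge|U|$. Thus
$\|\mathcal L\|\le\frac1{16}+CL^{-1/2}$, which proves (c). \qed

\smallskip
We apply the theorem for both $L$ and $L'$, with a common value of $A$.

\section{Perturbative flow equations}\label{s:pt}

\subsection{The flow and its derivatives}

Given scales $\ell_j$ and covariances $\Gamma_j$, we apply Theorem~\ref{t:step} on
$\R^d$ with
\begin{equation}\label{e:hbar}
 \Sigma_j=\hbar_j\Gamma_j,\qquad\hbar_{j+1}=L^{\ep/2}(1+q_4(K_j))^{1/2}\hbar_j .
\end{equation}
Here and below, $L$ is replaced by $L'$ in any step with $\ell_{j+1}=L'\ell_j$. Let
$h_j=(\hbar_j\ell_j^{d-\alpha})^{-1/2}$. Then $h_{j+1}=zh_j$.

On the torus of side $M$, let $Z_j$ be the Gaussian convolution of a function $Z_0$
with covariance $\sum_{i<j}\ell_i^{-(d-\alpha)}\Gamma_i(\cdot/\ell_i)$. By
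Theorem~\ref{t:step}(a,d), the representation
\begin{equation}\label{e:Zj}
 Z_j(h_j\Phi(\cdot/\ell_j))=e^{-M^d\sum_{i<j}\ell_i^{-d}q_0(K_i)}\,(I_{\mu_j}\circ K_j^M)(\Phi)
\end{equation}
passes from $j$ to $j+1$ as long as $\ell_{j+1}$ divides $M$. Here $K^M_j$ is the
torus version of $K_j$, and $\hbar_j,\mu_j$ do not depend on $M$.

The initial condition will depend on $\nu_0$. A prime on a coordinate denotes the
derivative with respect to $\nu_0$, with the $\Gamma_j$ fixed. We adjoin the
normalised derivatives to the coordinates, and set
\[
 \Kb=\Big(K,\ \frac{(\log\hbar,K)'}{\mu'},\ \frac{(\log\hbar,\mu,K)''}{(\mu')^2}\Big),
 \qquad Y=(\mu,\Kb).
\]
By the chain rule, $Y_{j+1}=\Rb(Y_j,\Sigma_j)$, where $\Rb$ is smooth near the origin
and does not depend on $\ep$. By Theorem~\ref{t:step}(c),
$\Rb((\mu,0),0)=(L^{d/2}\mu,0)$. The derivative of $\Rb$ in $Y$ at the origin is
\[
 \Tc(\mu,\Kb)=\big(L^{d/2}(\mu+q_2(K)),\ \mathbf L\Kb\big).
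\]
The operator $\mathbf L$ is block triangular. Its diagonal blocks are $\mathcal L$,
$L^{-d/2}\mathcal L$, $L^{-d}\mathcal L$, and the scalars $L^{-d/2}$, $L^{-d}$. We
weight the components of $\Kb$ so that $\|\mathbf L\|\le\frac14$. Near the origin,
and in every volume, we then have
\begin{equation}\label{e:contr}
 \|\Kb_{j+1}\|\le\tfrac13\|\Kb_j\|+C\|\Sigma_j\|,\qquad
 |\mu_j|\le\tfrac14|\mu_{j+1}|+C\|\Kb_j\| .
\end{equation}

The susceptibility and the specific heat will be expressed in terms of
\begin{equation}\label{e:PT}
 P_j=\hbar_j\ell_j^{-\alpha}\mu_j',\qquad
 T_j=\ell_j^{-d}(\mu_j')^2=P_j^2\ell_j^\ep\hbar_j^{-2}.
\end{equation}
By \eqref{e:mu} and \eqref{e:hbar}, there are smooth functions
$\Lambda_i(Y)=O(\|\Kb\|)$ such that
\[
 -\ell_j^{-d}q_0(K_j'')=T_j\Lambda_0(Y_j),\qquad P_{j+1}=e^{\Lambda_1(Y_j)}P_j,\qquad
 T_{j+1}=e^{\Lambda_2(Y_j)}T_j,
\]
and $e^{\Lambda_2}=e^{2\Lambda_1}/(1+q_4)$.

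\subsection{Centre manifold}

We use the following form of the centre manifold theorem \cite{FHW}. Let a $C^{k+1}$
map of a Banach space, not necessarily invertible, have a fixed point. Suppose that
the space is a direct sum of three closed subspaces, invariant under the derivative,
on which the spectrum lies respectively inside, on, and outside the unit circle.
Suppose that the last two subspaces have finite dimension. Then there is a locally
invariant $C^k$ manifold through the fixed point, tangent to the second subspace.

We apply this, with $k=10$, to the map
\[
 (\ep,\hbar,Y)\mapsto\big(\ep,\ L^{\ep/2}(1+q_4(K))^{1/2}\hbar,\ \Rb(Y,\hbar\Gamma^*)\big)
\]
at the origin. The last component is first extended to $\hbar<0$ as a $C^{11}$
function, by a finite linear combination of reflections. We obtain a locally
invariant graph $Y=W(\hbar)$, which is jointly $C^{10}$ in $(\ep,\hbar)$. The point
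$W(0)$ is a small fixed point of $\Rb(\cdot,0)$, and $1$ is not in the spectrum of
$\Tc$, so $W(0)=0$ for all small $\ep$. Let $\hbar\mapsto f(\hbar)$ be the map
induced on the graph.

\begin{prop}\label{p:nf}
There are $C^{10}$ functions $\mathsf G,\mathsf H,\mathsf U$ of $(\ep,\hbar)$, equal
to $1,1,0$ at $\hbar=0$, with the following property. Let
$s=s(\hbar)=\hbar^2\mathsf G(\hbar)$, $\hbar_+=f(\hbar)$ and $Y=W(\hbar)$. For small
$\hbar\ge0$ and $|\ep|$,
\begin{gather}
 s(\hbar_+)=L^{\ep-b(s)}s,\qquad
 e^{\Lambda_1(Y)}\mathsf H(\hbar_+)=L^{-a(s)}\mathsf H(\hbar),\label{e:nf1}\\
 \Lambda_0(Y)+e^{\Lambda_2(Y)}\mathsf U(\hbar_+)-\mathsf U(\hbar)
 =\tfrac n2\kappa s(\log L)(1+O(\hbar+|\ep|))\qquad(n\ge1).\label{e:nf2}
\end{gather}
The functions $a,b$ are bounded in $C^3$, vanish at $s=0$, and obey
\begin{equation}\label{e:ab}
 \partial_sa(0)=(n+2)\kappa+O(|\ep|),\qquad\partial_sb(0)=(n+8)\kappa+O(|\ep|).
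\end{equation}
For $\ep>0$, let $s_*$ be the solution of $b(s_*)=\ep$. Then $\theta=a(s_*)/\ep$
obeys \eqref{e:theta}.
\end{prop}

The proof requires two Feynman integrals. Let
$w(x)=\sum_{i\ge1}L^{(d-\alpha)i}\Gamma^*(L^ix)$, and
\[
 \mathsf B=\int w(x)^2dx,\qquad\mathsf S=\iint w(x)w(y)w(x-y)^2dx\,dy .
\]

\begin{lemma}\label{l:int}
As $\ep\downarrow0$, we have $\mathsf B=\kappa/\ep+O(1)$,
$2\mathsf S-\mathsf B^2=\kappa^2\mathcal A_d/(2\ep)+O(1)$, and $\int\hat w^3=O(1)$.
\end{lemma}

\begin{proof}
We use the measure $(2\pi)^{-d}dk$, for which $\int_{|k|>1}|k|^{-d-\ep}=\kappa/\ep$.
By Proposition~\ref{p:cov}, $\hat w$ is bounded, and $|k|^{-\alpha}-\hat w(k)$ is
nonnegative and decays rapidly. This gives the last claim. It also shows that
$e(k)=\hat w(k)^2-\one_{|k|>1}|k|^{-2\alpha}$ is bounded and decays rapidly, and
$\mathsf B=\kappa/\ep+\int e$.

Let $\Pi=\hat w*\hat w$. By the Riesz composition formula,
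$\Pi(k)=\Pi_0|k|^{-\ep}+O(|k|^{-\alpha})$ for $|k|\ge1$, where
\[
 \Pi_0=\frac{\Gamma(\frac{d-\alpha}2)^2\,\Gamma(\frac\ep2)}
 {(4\pi)^{d/2}\,\Gamma(\frac\alpha2)^2\,\Gamma(d-\alpha)}
 =\frac\kappa\ep\big(1+\tfrac12\mathcal A_d\ep+O(\ep^2)\big).
\]
For $|k|\le1$, we have $\Pi(k)=O(1)+\int_{|q|>2}|q|^{-2\alpha}(1+O(|q|^{-1}))$.
Hence $\Pi(k)=\kappa/\ep+O(\log(2+|k|))$ for all $k$. Therefore
\[
 \mathsf S=\int\hat w^2\,\Pi=\frac{\kappa\Pi_0}{2\ep}+\frac\kappa\ep\int e+O(1).
\]
The term $\ep^{-1}\int e$ cancels in $2\mathsf S-\mathsf B^2$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{p:nf}}

\noindent\emph{Definition of $\mathsf G,\mathsf H,\mathsf U$.}
At a small constant boson field, $(I_\mu\circ K)/I_\mu^\V$ is the partition function
of a gas of disjoint connected polymers. Its activities $K(X)/I_\mu^X$ have Taylor
series in the field which are bounded by $\|K\|(C/A)^{|X|}$. The cluster expansion
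\cite{KP} therefore converges, uniformly in the volume. For
$K\in\mathcal K(\R^d)$, it defines the infinite-volume version of
$-|\V|^{-1}\log(I_\mu\circ K)$ as a series $v_0+v_2\tau+v_4\tau^2+\cdots$. The $v_i$
are analytic in $(\mu,K)$, and $(v_0,v_2,v_4)=(0,\mu,1)$ when $K=0$.

With $\varsigma=1-\hbar v_2\int w$, we define
\[
 \mathsf G=\frac{v_4}{\varsigma^4},\qquad
 \mathsf H=\frac1{\varsigma^2}\,\frac{(\hbar v_2)'}{\hbar\mu'},\qquad
 \mathsf U=-\frac{v_0''}{(\mu')^2}.
\]
By the chain rule these are smooth functions of $(\ep,\hbar,Y)$, and we evaluate them
at $Y=W(\hbar)$. Equations \eqref{e:nf1} now define $a$ and $b$ as $C^{10}$ functions
of $(\ep,\sqrt s)$ which vanish at $s=0$. It remains to find their Taylor
coefficients.

\smallskip\noindent\emph{A continuum flow.}
Consider the flow with $\ell_j=L^j$, $\Gamma_j=\Gamma^*$, $\hbar_0=\sqrt g$,
$\mu_0=\nu_0/\hbar_0$ and $\Kb_0=0$. For fixed $j$, $(\hbar_j,Y_j)$ is smooth in
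$(\hbar_0,\mu_0)$ near the origin. By \eqref{e:Zj}, this flow represents the
convolution of $e^{-\int(g\tau^2+\nu_0\tau)}$ with the covariance
$w_j=\sum_{i<j}L^{-(d-\alpha)i}\Gamma^*(\cdot/L^i)$. As $M\to\infty$, the
coefficients of $1,\tau,\tau^2$ in $-M^{-d}\log Z_j$ at a constant field converge to
\[
 u_j=\sum_{i<j}L^{-di}q_0(K_i)+L^{-dj}v_0,\qquad\nu_j=L^{-\alpha j}\hbar_jv_2,\qquad
 g_j=L^{-\ep j}\hbar_j^2v_4,
\]
where $v_i=v_i(\mu_j,K_j)$. All derivatives in $(\hbar_0,\mu_0)$ are bounded
uniformly in $M$, so they converge as well. The Taylor series of $u_j,\nu_j,g_j$ are
therefore the usual formal power series in $(g,\nu_0)$, given by connected amputated
diagrams with propagator $w_j$ at zero external momentum.

Let $\varsigma_j=1-\nu_j\int w_j$. Then $\hat\nu_j=\nu_j/\varsigma_j$ and
$\hat g_j=g_j/\varsigma_j^4$ are the corresponding sums of one-particle irreducible
diagrams. Also $\hat\nu_j'=\nu_j'/\varsigma_j^2$, and
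$L^{-\alpha j}\int w_j=\int w+O(L^{-\alpha j})$.

We now take $\mu_0$ to be a polynomial in $\hbar_0$ with no constant term, and
consider Taylor polynomials in $\hbar_0$ of order $8$. A sequence of these is
\emph{tame} if its coefficients are $O(j^CL^{C|\ep|j})$. It is \emph{negligible} if
it is $2^{-j}$ times a tame sequence. We write $\simeq$ for equality up to a
negligible sequence.

We claim that $\mu_0$ can be chosen so that $\hbar_j/\hbar_0$ is tame and
$y_j=Y_j-W(\hbar_j)$ is negligible. By invariance of the graph,
\[
 \hbar_{j+1}=f(\hbar_j)\big(1+F_1(\hbar_j,y_j)y_j\big),\qquad
 y_{j+1}=\big(\Tc+F_2(\hbar_j,y_j)\big)y_j,
\]
where $F_1,F_2$ are $C^9$ and $F_2(0,0)=0$. We use induction on the order $p$. The
coefficient of $\hbar_0^p$ obeys $y^{(p)}_{j+1}\simeq\Tc y^{(p)}_j$. Its
$\Kb$-component is therefore negligible. Its $\mu$-component is negligible for
exactly one value of $\mu_0^{(p)}$, obtained by solving the recursion backwards from
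$j=\infty$. The coefficient of $\hbar_0^{p+1}$ in $\hbar_j$ obeys a linear recursion
with multiplier $L^{\ep/2}$ and a tame source, so it is tame. This proves the claim.

It follows that
\begin{gather}
 g^{-1}s(\hbar_j)\simeq g^{-1}L^{\ep j}\hat g_j,\qquad
 L^{-b(s(\hbar_j))}\simeq\frac{\hat g_{j+1}}{\hat g_j},\qquad
 L^{-a(s(\hbar_j))}\simeq\frac{\hat\nu'_{j+1}}{\hat\nu'_j},\label{e:match1}\\
 gT_j\,\mathsf e(\hbar_j)\simeq-g(u_{j+1}''-u_j''),\label{e:match2}
\end{gather}
where $\mathsf e$ is the left-hand side of \eqref{e:nf2}.

\smallskip\noindent\emph{Parity.}
The coefficients of $\hat\nu_j/\hbar_0$ tend to zero as $j\to\infty$, since this
sequence is $L^{-\alpha j}$ times a tame one. But $\hat\nu_j-\nu_0$ is $g$ times a
power series in $(g,\nu_0)$. So the lowest odd power of $\hbar_0$ in $\nu_0$, if
there were one, would have the same coefficient in every $\hat\nu_j$. Hence $\nu_0$
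is a polynomial in $g$, and the right-hand sides in \eqref{e:match1} are even in
$\hbar_0$.

Thus $\sqrt{s(\hbar_j)}$ is odd in $\hbar_0$, up to a negligible sequence. Its linear
coefficient is $L^{\ep j/2}$, so its compositional inverse is tame. By
\eqref{e:match1}, the odd Taylor coefficients of $a$ and $b$ in $\sqrt s$, up to
order $7$, are negligible. They do not depend on $j$, so they vanish. Consequently
$a$ and $b$ are bounded in $C^3$ as functions of $s$.

\smallskip\noindent\emph{Coefficients.}
Let $\ep>0$ and $\bar g=L^{\ep j}g$. The Fourier transform of
$L^{(d-\alpha)j}w_j(L^j\cdot)$ increases to $\hat w$. So, through relative order
$\bar g^2$, the series $L^{\ep j}\hat g_j$ and $\hat\nu_j'$ converge to the standard
two-loop expressions (see, e.g., \cite[Section~2]{BGHS})
\begin{align*}
 \mathsf s(\bar g)&=\bar g-(n+8)\mathsf B\bar g^2
 +\big[(n^2+6n+20)\mathsf B^2+4(5n+22)\mathsf S+O(1)\big]\bar g^3,\\
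 \mathsf P(\bar g)&=1-(n+2)\mathsf B\bar g
 +\big[(n+2)^2\mathsf B^2+6(n+2)\mathsf S+O(1)\big]\bar g^2 .
\end{align*}
The terms $O(1)$ come from the insertion of $\nu_0$, or of a tadpole, into the
one-loop diagram. These insertions add up to the first-order part of
$L^{\alpha j}\hat\nu_j$, which converges to
$\bar g\,\partial_\hbar v_2(W(\hbar))|_{\hbar=0}$. The terms are therefore bounded
multiples of $\int\hat w^3$, uniformly in $\ep$.

By \eqref{e:match1}, modulo $\bar g^3$,
\[
 L^{\ep-b(\mathsf s(\bar g))}=\frac{\mathsf s(L^\ep\bar g)}{\mathsf s(\bar g)},\qquad
 L^{-a(\mathsf s(\bar g))}=\frac{\mathsf P(L^\ep\bar g)}{\mathsf P(\bar g)}.
\]
Let $\ep-\mathsf b$ and $-\mathsf a$ be
$\ep\bar g\partial_{\bar g}\log\mathsf s$ and
$\ep\bar g\partial_{\bar g}\log\mathsf P$, expanded to second order in
$s=\mathsf s(\bar g)$. With $x=\mathsf Bs$, a direct calculation gives
\[
 \mathsf b(s)=\ep\big[(n+8)x-4(5n+22)\,r_1x^2\big],\qquad
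 \mathsf a(s)=\ep(n+2)\big[x-6r_2x^2\big],
\]
where, by Lemma~\ref{l:int},
$r_i=(2\mathsf S-\mathsf B^2+O(1))/\mathsf B^2=\frac12\mathcal A_d\ep+O(\ep^2)$. In
particular, $\mathsf a$ and $\mathsf b$ have bounded coefficients as polynomials in
$s$.

Modulo $s^3$, the functions $a(s)$ and $b(s)$ are thus the averages of $\mathsf a$
and $\mathsf b$, over time $\log L$, along the solution of
$\dot s=s(\ep-\mathsf b(s))$ started from $s$. The remainders are $O(s^3)$ uniformly
in $\ep$, by the $C^3$ bound. This gives \eqref{e:ab} for $\ep>0$, so $s_*=O(\ep)$.
The solution started from $s_*$ moves by $O(\ep|\ep-\mathsf b(s_*)|)$. Hence
$\mathsf b(s_*)=\ep+O(\ep^3)$ and $a(s_*)=\mathsf a(s_*)+O(\ep^3)$. Therefore
\[
 x_*=\frac1{n+8}+\frac{2(5n+22)}{(n+8)^3}\mathcal A_d\ep+O(\ep^2),\qquad
 \theta=(n+2)(x_*-3\mathcal A_d\ep x_*^2)+O(\ep^2),
\]
which is \eqref{e:theta}.

Finally, $-u_j''=\frac n2\int w_j^2+O(g)$ and $gT_j=1+O(\hbar_0)$. By
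\eqref{e:match2}, $\mathsf e(\hbar)=e_2\hbar^2+O(\hbar^3)$ for either sign of $\ep$.
For $\ep>0$, we obtain
$e_2=\frac n2(L^\ep-1)\mathsf B=\frac n2\kappa\log L+O(\ep)$. The coefficients $e_2$,
$\partial_sa(0)$ and $\partial_sb(0)$ are Lipschitz in $\ep$, so \eqref{e:nf2} and
\eqref{e:ab} also hold for $\ep\le0$. \qed

\smallskip
For $\ep\le0$, we set $s_*=0$. Let $\phi(s)=L^{\ep-b(s)}s$. For small $s\ge0$, the
function $\phi$ is increasing, and $\phi(s)$ lies between $s$ and $s_*$. Moreover,
\begin{equation}\label{e:div}
 |a(s)-\theta b(s)|\le Cs|\ep-b(s)|\le C|\phi(s)-s| .
\end{equation}
For $\ep>0$, the first inequality holds because $a-\theta b$ vanishes at $0$ and at
$s_*$. For $\ep\le0$, it follows from \eqref{e:ab}.

\section{Global renormalisation group flow}\label{s:flow}

We use the following elementary estimate several times.

\begin{lemma}\label{l:hyp}
Let $\mathcal M(u,v)=(\Lambda u+l(v),\mathcal Sv)$ be a bounded operator on the sum
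of $\R$ and a Banach space, with $\Lambda\ge4$ and $\|\mathcal S\|<\lambda\le2$.
There are $\delta_1,C>0$ with the following property. Let $E_j>0$ obey
$\lambda\le E_{j+1}/E_j\le2$. Suppose that $y_j=(u_j,v_j)$, $j_0\le j\le j_1$, obeys
\[
 \|y_{j+1}-\mathcal My_j\|\le\delta_1\|y_j\|+E_j,\qquad
 \|v_{j_0}\|\le\delta_1\|y_{j_0}\|+E_{j_0},\qquad|u_{j_1}|\le E_{j_1}.
\]
Then $\|y_j\|\le CE_j$. The same holds for $j_1=\infty$, with the last hypothesis
replaced by boundedness of $u_j$.
\end{lemma}

\begin{proof}
Let $\omega=\max_j\|y_j\|/E_j$. Forward iteration gives
$\|v_j\|\le C(1+\delta_1\omega)E_j$. Then
$|u_j|\le\frac14|u_{j+1}|+C(1+\delta_1\omega)E_j$, and backward iteration gives the
same bound for $u_j$. So $\omega\le C(1+\delta_1\omega)$, and $\omega\le2C$ for small
$\delta_1$. For an infinite sequence, add $2^{j-j_1}\sup_i|u_i|$ to $E_j$ and let
$j_1\to\infty$.
\end{proof}

\subsection{Construction of the critical initial value}

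Let $\ell_0$ be the least power of $L$ which exceeds $g^{-1/24}$, and set
\[
 \hbar_0=(g\ell_0^\ep)^{1/2},\qquad\mu_0=\nu_0\ell_0^\alpha/\hbar_0 .
\]
Then $P_0=1$ and $T_0=1/g$. We place the lattice at $(\Z+\frac12)^d$. Then
$Z_0(h_0\Phi(\cdot/\ell_0))=\prod_BI_\pi(B)$, where $I_\pi$ has $\lambda=1$ and
$\mu=\mu_0$, and $\pi$ is uniform on the $\ell_0^d$ rescaled lattice points of $B$.
So \eqref{e:Zj} holds for $j=0$, with $K_0(X)=(I_\pi-I_{\mu_0})^X$. By
Lemma~\ref{l:norm}(i), the Cauchy estimates, and Proposition~\ref{p:cov}, for
$|\mu_0|\le\frac12$ we have
\begin{equation}\label{e:init}
 \hbar_0\le\delta,\qquad\|\Kb_0\|+\|\partial_{\mu_0}\Kb_0\|\le C/\ell_0\le C\delta,
 \qquad\|\Sigma_0\|\le Cg^{1/2}\ell_0^{11}\le C\delta .
\end{equation}

Let $\xi=m^{-2/\alpha}$. The \emph{mass scale} $j_m$ is the least $j\ge0$ with
$\ell_j\ge\xi$; it is infinite if $m=0$. The sequence $(\ell_j)$ is
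\emph{admissible} if $\ell_{j+1}=L\ell_j$ for all $j<j_m$. For an admissible
sequence, since $L$ is large, Proposition~\ref{p:cov} gives
\begin{equation}\label{e:Gam}
 \|\Gamma_j-\Gamma^*\|\le C(4^{-j}+4^{j-j_m})\quad(1\le j\le j_m),\qquad
 \|\Gamma_j\|\le C4^{j_m-j}\quad(j>j_m).
\end{equation}

We fix a small $\delta_0>0$, such that the results of Section~\ref{s:pt} apply when
$|\mu|$, $\|\Kb\|$, $\|\Sigma\|$ are at most $\delta_0$, and such that errors
$O(\delta_0)\|y_j\|$ are permitted in Lemma~\ref{l:hyp}. We may also assume that
$\hbar_{j+1}\le\frac43\hbar_j$ in this domain. The number $\delta$ of \eqref{e:X} is
taken to be much smaller than $\delta_0$.

\begin{prop}\label{p:flow}
Let $m^2\in[0,1]$, and let $(\ell_j)$ be admissible. There is a unique
$\nu_0=\nu_0^c$ for which $|\mu_j|\le\delta_0$ for all $j$. It obeys
$|\nu_0^c|\le\delta$, and it is continuous in $m^2$ and in the sequence $(\ell_j)$,
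with the product topology. For this initial value,
\begin{gather}
 \|Y_j\|+\|\Sigma_j\|\le C\delta\,2^{-(j-j_m)_+}\qquad(j\ge0),\label{e:flow1}\\
 \hbar_j\le C\delta,\qquad
 \|Y_j-W(\hbar_j)\|\le C\delta(2^{-j}+2^{j-j_m})\qquad(j\le j_m).\label{e:flow2}
\end{gather}
\end{prop}

\begin{proof}
Let $y_j=Y_j-W(\hbar_j)$ and $s_j=s(\hbar_j)$. For $j<j_m$, and as long as the flow
is small, invariance of the graph and \eqref{e:init}--\eqref{e:Gam} give
\begin{equation}\label{e:shadow}
 \|y_{j+1}-\Tc y_j\|\le C\delta_0\|y_j\|+C\delta\one_{j=0}+C\hbar_j(4^{-j}+4^{j-j_m}),
 \qquad s_{j+1}=\phi(s_j)e^{O(\|y_j\|)}.
\end{equation}

We first show, by induction on $N$, that if $|\mu_j|\le\delta_0$ for $j\le N$, then
\begin{equation}\label{e:apriori}
 \hbar_{j\wedge j_m}+\|\Kb_j\|+\|\Sigma_j\|\le C_2\delta\qquad(j\le N).
\end{equation}
The case $N=0$ is \eqref{e:init}. The bound for $N-1$ implies that the left-hand side
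is at most $\delta_0$ for $j\le N$. Let $N_1=N\wedge j_m$. By Lemma~\ref{l:hyp}, with
$E_j=C(2^{-j}+2^{j-N_1})$, we have $\sum_{j\le N_1}\|y_j\|\le C$. Since
$\phi(s)\le\max\{s,s_*\}$, it follows that
$s_j\le C\max\{s_0,s_*\}\le C\delta^2$ for $j\le N_1$. By \eqref{e:Gam},
$\|\Sigma_j\|\le C\delta3^{-(j-j_m)_+}$ for $j\le N$, and then \eqref{e:contr} bounds
$\Kb_j$. None of these constants depends on $C_2$, so the induction is advanced.

Let $\mathcal I_N$ be the set of $\nu_0$ for which $|\mu_j|\le\delta_0$ for all
$j\le N$. On this set, $\mu'_{j+1}\ge2\mu_j'>0$ for $j\le N$. If
$\mu_N=\pm\delta_0$, then $\pm\mu_{N+1}>\delta_0$, by \eqref{e:mu} and
\eqref{e:apriori}. By induction, $\mathcal I_N$ is a compact interval which $\mu_N$
maps increasingly onto $[-\delta_0,\delta_0]$. These intervals are nested, and they
shrink to a point $\nu_0^c$. Each $\mu_j$ is continuous in the parameters, so
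uniqueness and compactness imply that $\nu_0^c$ is continuous.

The bound \eqref{e:flow1} follows from \eqref{e:contr}, by forward iteration for
$\Kb$ and backward iteration for $\mu$. A second application of Lemma~\ref{l:hyp} to
\eqref{e:shadow}, with $E_j=C\delta(2^{-j}+2^{j-j_m})$, gives \eqref{e:flow2}.
\end{proof}

\subsection{Infinite volume limit}

From now on, $\nu_0=\nu_0^c$. Let $\nu^*(m^2)=\nu_0^c+m^2$. For $m^2>0$, the limits
$P_\infty$ and $T_\infty$ exist and are positive, by \eqref{e:flow1}.

\begin{prop}\label{p:limit}
Let $(\ell_j)$ be admissible for all $m^2\in[m_0^2,1]$, where $m_0>0$. Then $\nu^*$ is
strictly increasing on this interval. The susceptibility and pressure converge along
$M=\ell_N$, and at $\nu=\nu^*(m^2)$ the limits obey
\begin{equation}\label{e:limit}
 \chi=m^{-2},\qquad\frac{\partial\chi}{\partial\nu}=-m^{-4}P_\infty,\qquad
 c_H=\sum_{j\ge0}T_j\Lambda_0(Y_j).
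\end{equation}
These quantities are continuous in $m^2$ and in $(\ell_j)$.
\end{prop}

\begin{proof}
Let $M=\ell_N$ with $N>j_m$. At scale $N$, the torus is a single block. The covariance
$\Sigma$ which remains to be integrated is the periodisation of
$\hbar_N\sum_{j\ge N}(\ell_N/\ell_j)^{d-\alpha}\Gamma_j(\ell_N\cdot/\ell_j)$. Hence
\[
 \|\Sigma\|\le C\hbar_N\sum_{j\ge N}(\ell_j/\ell_N)^\alpha a_j^{-2}\le C2^{j_m-N}.
\]
By \eqref{e:contr} on the torus, $\Kb_N^M$ obeys the same bound.

Consider $-\log\E_\Sigma(I_\mu+K)^\sharp$ at the constant field $(u,0,\dots,0)$.
Write its value at $u=0$ as $\mathcal E_0$, and its second derivative there as
$\mu+\mathcal E_2$. By Lemma~\ref{l:norm}, the $\mathcal E_i$ are smooth in
$(\mu,K,\Sigma)$. They vanish when $K=0$ and $\Sigma=0$. So $\mathcal E_i$,
$\mathcal E_i'/\mu_N'$ and $\mathcal E_i''/(\mu_N')^2$ are all $O(2^{j_m-N})$.

By \eqref{e:chiZ} and \eqref{e:Zj},
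$\chi_M=m^{-2}-m^{-4}\hbar_N\ell_N^{-\alpha}(\mu_N+\mathcal E_2)$, which tends to
$m^{-2}$. Likewise $p_M$ converges. For fixed $m$, derivatives in $\nu$ are
derivatives in $\nu_0$, so
\[
 \frac{\partial\chi_M}{\partial\nu}=-m^{-4}P_N\big(1+O(2^{j_m-N})\big),\qquad
 \frac{\partial^2p_M}{\partial\nu^2}=\sum_{j<N}T_j\Lambda_0(Y_j)+O(T_N2^{j_m-N}).
\]
These converge uniformly on the interval $\nu^*([m_0^2,1])$, so limits and derivatives
can be interchanged. The continuity follows from Proposition~\ref{p:flow} and
dominated convergence. Finally, $\nu^*$ is increasing because $\chi$ is decreasing in
both $\nu$ and $m^2$.
\end{proof}

We apply this with $\ell_j=\ell_0L^j$, and define
$\nu_c=\lim_{m\downarrow0}\nu^*(m^2)$. Then $\nu^*(1)-\nu_c\ge1-2\delta>\frac12$, so
$\nu_c$ has the properties stated before Theorem~\ref{t:chi}. By \eqref{e:limit}, at
$\nu=\nu^*(m^2)$,
\begin{equation}\label{e:t}
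 \xi=\chi^{1/\alpha},\qquad t=\int_0^{m^2}\frac{dv}{P_\infty(v)} .
\end{equation}

\begin{lemma}\label{l:two}
The functions $\nu^*$, $P_\infty$ and $c_H$ of $m^2\in(0,1]$ are unchanged if the
roles of $L$ and $L'$ are interchanged.
\end{lemma}

\begin{proof}
Fix $m_0^2<\frac14$, and let $N$ be large. Let the first sequence of scales run
through powers of $L$ up to $L^N$, and then take $N$ steps of ratio $L'$. Let the
second run through powers of $L'$ up to $(L')^N$, and then take $N$ steps of ratio
$L$. From $(LL')^N$ onwards, both take steps of ratio $L$. For $m^2\ge m_0^2$, the
first sequence is admissible for $L$, and the second for $L'$.

The two sequences eventually coincide, so they define the same functions $\chi$ and
$p$ of $\nu$. The two intervals $\nu^*([m_0^2,1])$ both contain $\frac12$. On each of
them, $\chi$ is strictly decreasing with range $[1,m_0^{-2}]$. Hence the two functions
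$\nu^*$ agree, and by \eqref{e:limit} so do $P_\infty$ and $c_H$. Now let
$N\to\infty$, and use continuity in the sequence of scales.
\end{proof}

From now on, $\ell_j=\ell_0L^j$.

\section{Proof of Theorem~\ref{t:unif}}\label{s:unif}

Let $j\le j_m$, $s_j=s(\hbar_j)$, and $E_j=\delta(2^{-j}+2^{j-j_m})$. Then
$\sum_{j\le j_m}E_j\le4\delta$. By \eqref{e:flow2}, the identities \eqref{e:nf1} hold
along the flow up to factors $e^{O(E_j)}$.

Since $\phi(s)$ lies between $s$ and $s_*$,
\[
 |\phi(s_j)-s_j|=|s_j-s_*|-|\phi(s_j)-s_*|\le|s_j-s_*|-|s_{j+1}-s_*|+CE_j .
\]
We sum over $j$ and use \eqref{e:div}, to obtain
\begin{equation}\label{e:var}
 \sum_{j<j_m}|a(s_j)-\theta b(s_j)|\le C\sum_{j<j_m}|\phi(s_j)-s_j|\le C\delta .
\end{equation}
Let $\Xc_j=\prod_{i<j}L^{b(s_i)}$. By \eqref{e:nf1}, \eqref{e:var} and \eqref{e:PT},
\begin{equation}\label{e:XPT}
 \Xc_js_j=(1+O(\delta))g\ell_j^\ep,\qquad P_j=(1+O(\delta))\Xc_j^{-\theta},\qquad
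 gT_j=(1+O(\delta))\Xc_j^{1-2\theta}.
\end{equation}
With \eqref{e:ab}, the first of these gives
\begin{equation}\label{e:dX}
 \Xc_{j+1}-\Xc_j=\Xc_j(L^{b(s_j)}-1)
 =(1+O(\delta))(n+8)\kappa g\int_{\ell_j}^{\ell_{j+1}}r^{\ep-1}dr .
\end{equation}

The function $\Xc$ of \eqref{e:X} obeys $\Xc(\ell_0)=1+O(\delta)$, and
\begin{equation}\label{e:slow}
 0\le\xi\frac{d\Xc}{d\xi}=(n+8)\kappa g+\ep(\Xc-1)\le C\delta\,\Xc .
\end{equation}
Hence $\Xc_{j_m}=(1+O(\delta))\Xc(\xi)$. By \eqref{e:flow1},
$P_\infty=(1+O(\delta))P_{j_m}=(1+O(\delta))\Xc(\xi)^{-\theta}$. By \eqref{e:slow},
for $v\le m^2$ the ratio $\Xc(v^{-1/\alpha})/\Xc(\xi)$ lies between $1$ and
$(m^2/v)^{C\delta}$. So \eqref{e:t} gives $t=(1+O(\delta))m^2\Xc(\xi)^\theta$, which
is \eqref{e:unif1}.

For the specific heat, \eqref{e:nf2}, \eqref{e:ab} and \eqref{e:flow2} give, for
$j<j_m$,
\begin{equation}\label{e:tele}
 T_j\Lambda_0(Y_j)+T_{j+1}\mathsf U(\hbar_{j+1})-T_j\mathsf U(\hbar_j)
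 =T_j\Big[\frac{n\,(1+O(\hbar_j+|\ep|))}{2(n+8)}\log\frac{\Xc_{j+1}}{\Xc_j}+O(E_j)\Big].
\end{equation}
We multiply by $g$ and sum over $j<j_m$. By \eqref{e:XPT}, the main term is a Riemann
sum for $\frac n{2(n+8)}\int_1^{\Xc_{j_m}}u^{-2\theta}du$, with relative error
$O(\delta)$. The boundary terms, the terms $O(E_j)$, the scales $j\ge j_m$ in
\eqref{e:limit}, and the replacement of $\Xc_{j_m}$ by $\Xc(\xi)$ each contribute at
most
\[
 C\delta\max\{1,\Xc(\xi)^{1-2\theta}\}\le C\delta\Big(1+\int_1^{\Xc(\xi)}u^{-2\theta}du\Big).
\]
This proves \eqref{e:unif2}. \qed

\section{Proof of Theorems~\ref{t:chi}, \ref{t:cH} and \ref{t:log}}\label{s:sharp}

In this section, $g$ and $\ep$ are fixed and $m\downarrow0$. Constants may depend on
$g$ and $\ep$, except in bounds which display a factor $\delta$. Let
$x_j=(\log\hbar_j,Y_j)$. A superscript $0$ refers to the flow with $m=0$.

\subsection{Flow near the mass scale}

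For $\ep>0$, let $\hbar_*$ be given by $s(\hbar_*)=s_*$, and let $Y_*=W(\hbar_*)$ and
$x_*=(\log\hbar_*,Y_*)$. Note that $a_{j_m}\in[1,L^\alpha)$ is a periodic function of
$\log\xi$ with period $\log L$. It does not depend on $g$, because each $\ell_j$ is a
power of $L$.

\begin{lemma}\label{l:comp}
(i) For $j\le j_m$, we have $\|x_j-x_j^0\|\le C\delta\,2^{j-j_m}$.

(ii) If $\ep>0$, then $x_j^0=x_*+O(L^{-\ep j/2})$. If $\ep=0$, then $\hbar_j^0\to0$.

(iii) Let $\ep>0$ and $k=\lfloor\ep j_m\rfloor$. There are points $x_i^{(a)}$, for
$i\in\Z$ and $a\in[1,L^\alpha)$, which are independent of $g$, such that
$\|x_{j_m+i}-x_i^{(a_{j_m})}\|\le C2^{-k/2}$ for $|i|\le k$.
\end{lemma}

\begin{proof}
Let $y$ be the difference of the states $x,\tilde x$ of two flows. If
$\hbar\ge\tilde\hbar$, then
$\Sigma-\tilde\Sigma=(1-\tilde\hbar/\hbar)\Sigma+\tilde\hbar(\Gamma-\tilde\Gamma)$.
So, by \eqref{e:flow1}, the difference after one step obeys
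\begin{equation}\label{e:diff}
 \|y_+-\mathcal My\|\le C\delta_0\|y\|+C\min\{\hbar,\tilde\hbar\}\|\Gamma-\tilde\Gamma\| .
\end{equation}
Here $\mathcal M$ is as in Lemma~\ref{l:hyp}, with $u=\mu$, $v=(\log\hbar,\Kb)$ and
$\mathcal S(\sigma,\Kb)=(\sigma+\frac12q_4(K),\mathbf L\Kb)$. We have
$\|\mathcal S\|\le1$ in the norm $|\sigma|+C\|\Kb\|$.

(i) By Proposition~\ref{p:cov}, the last term in \eqref{e:diff} is at most
$C\delta4^{j-j_m}$. The two flows have the same $\hbar_0$, so \eqref{e:init} gives the
initial condition in Lemma~\ref{l:hyp}. The final condition at $j_m$ follows from
\eqref{e:flow1}. We apply the lemma with $E_j=C\delta2^{j-j_m}$.

(ii) We have $s^0_{j+1}=\phi(s_j^0)e^{O(2^{-j})}$. By \eqref{e:var}, $s_j^0$
converges, and its limit is a fixed point of $\phi$. For $\ep=0$, the only fixed point
is $0$. For $\ep>0$, we have $s_j^0\ge c\min\{s_0,s_*\}$, so the limit is $s_*$. The
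derivative of $\phi$ there is $1-\ep(\log L)(1+O(\ep))<L^{-\ep/2}$. This gives the
rate for $s_j^0$, and \eqref{e:flow2} gives it for $Y_j^0$.

(iii) Consider two flows with the same value of $a_{j_m}$, and possibly different
values of $g$. Label the scales of each by $i=j-j_m$, and define $k$ using the smaller
mass scale. At $i=-k$, both flows are within $O(2^{-k})$ of $x_*$, by (i) and (ii). By
Proposition~\ref{p:cov}, both covariances at step $i$ are close to the same
$\Gamma^{(a)}$. The last term in \eqref{e:diff} is therefore at most
$C(\frac43)^{j_m+i}4^{-j_m-i}\le C2^{-k}$ for $i\ge-k$. Lemma~\ref{l:hyp}, with
$E_i=C2^{-k}2^{(i+k)/4}$, shows that the flows differ by $O(2^{-k/2})$ for
$|i|\le k$. So $x_{j_m+i}$ is Cauchy as $j_m\to\infty$ with $a_{j_m}$ fixed, and its
limit has the required properties.
\end{proof}

We separate the effect of the mass by writing
\begin{equation}\label{e:split}
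 P_\infty=P^0_{j_m}e^{R_1},\qquad c_H=\sum_{j<j_m}T^0_j\Lambda_0(Y_j^0)+T^0_{j_m}R_0,
\end{equation}
where
\[
 R_1=\sum_{j\ge0}\big[\Lambda_1(Y_j)-\one_{j<j_m}\Lambda_1(Y^0_j)\big],\qquad
 R_0=\sum_{j\ge0}\frac{T_j\Lambda_0(Y_j)-\one_{j<j_m}T_j^0\Lambda_0(Y^0_j)}{T^0_{j_m}} .
\]
By Lemma~\ref{l:comp}(i) and \eqref{e:flow1}, the terms of $R_1$ are
$O(\delta2^{-|j-j_m|})$. The same is true with $\Lambda_2$ in place of $\Lambda_1$,
and $\log(T_j/T^0_{j\wedge j_m})$ is a partial sum of that series. Also
$T_j^0/T^0_{j_m}\le(\frac43)^{j_m-j}$ for $j\le j_m$. So the terms of $R_0$ are
$O(\delta(\frac23)^{|j-j_m|})$.

\subsection{Proof of Theorems~\ref{t:chi} and \ref{t:cH}}

Let $\ep>0$ and $\varrho=(1-2\theta)\ep$. By \eqref{e:theta}, $\varrho>0$ for $n\le3$
and $\varrho<0$ for $n\ge4$. For $n=4$, we have
$\varrho=-\frac13\mathcal A_d\ep^2+O(\ep^3)$.

By Lemma~\ref{l:comp}(ii,iii), each term of $R_0$ or $R_1$ with $|j-j_m|\le k$ is
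within $O(k(\frac43)^k2^{-k/2})$ of a limit which depends only on $j-j_m$ and
$a_{j_m}$. Since $\frac43<\sqrt2$, there is a $c>0$ such that
\begin{equation}\label{e:R}
 R_l=R_l^\infty(a_{j_m})+O(\xi^{-c}),\qquad R_l^\infty=O(\delta)\qquad(l=0,1),
\end{equation}
and the functions $R_l^\infty$ are independent of $g$.

By \eqref{e:nf1}, $e^{\Lambda_1(Y_*)}=L^{-\theta\ep}$. By Lemma~\ref{l:comp}(ii) and
\eqref{e:PT}, there is therefore a constant $\mathsf z=\mathsf z(g)>0$ such that
\[
 P_j^0=\mathsf z\,\ell_j^{-\theta\ep}(1+O(\ell_j^{-c})),\qquad
 T_j^0=\mathsf z^2\hbar_*^{-2}\ell_j^\varrho(1+O(\ell_j^{-c})).
\]
Let $c_H^*=0$ if $\varrho>0$, and $c_H^*=\sum_{j\ge0}T_j^0\Lambda_0(Y_j^0)$ if
$\varrho<0$. Summation of the geometric series gives, with a smaller $c$,
\[
 \sum_{j<j_m}T_j^0\Lambda_0(Y_j^0)=c_H^*+T^0_{j_m}
 \Big(\frac{\Lambda_0(Y_*)}{L^\varrho-1}+O(\xi^{-c})\Big).
\]
For $n\ge1$, by \eqref{e:nf2} at the fixed point, where $e^{\Lambda_2}=L^\varrho$,
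\[
 \frac{\Lambda_0(Y_*)}{L^\varrho-1}=\frac{n\,(1+O(\delta))}{2(n+8)(1-2\theta)}+O(\delta).
\]
The first term has the sign of $\varrho$. Since $|1-2\theta|<1$, it dominates both the
second term and $R_0^\infty$.

With \eqref{e:split} and \eqref{e:R}, we conclude that
\begin{equation}\label{e:per}
 P_\infty=\mathsf z\,\xi^{-\theta\ep}\big(\Pi_1(\log\xi)+O(\xi^{-c})\big),\qquad
 c_H=c_H^*+\mathsf z^2\xi^\varrho\big(\Pi_2(\log\xi)+O(\xi^{-c})\big).
\end{equation}
The functions $\Pi_1,\Pi_2$ have period $\log L$ and are independent of $g$. They are
bounded, and bounded away from zero, with $\Pi_1>0$ and $\varrho\Pi_2>0$. They are
continuous, since \eqref{e:per} exhibits them as locally uniform limits of continuous
functions.

By Lemma~\ref{l:two}, the same functions $P_\infty$ and $c_H$ also obey \eqref{e:per}
with $L'$ in place of $L$. Comparison of the two formulas shows that the values of
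$\theta$ agree, and so do those of $c_H^*$. It also shows that $\Pi_l(u)$ is a constant
multiple of $\lim_{N\to\infty}\tilde\Pi_l(u+N\log L)$, where $\tilde\Pi_l$ has period
$\log L'$. Hence $\Pi_l$ has both periods. Their ratio is irrational, because $L$ and
$L'$ are coprime. So $\Pi_1$ and $\Pi_2$ are constant.

Let $1/\gamma=1-\theta\ep/\alpha$. By \eqref{e:t},
$t=\gamma(\mathsf z\Pi_1)^{-1}m^{2/\gamma}(1+O(m^c))$. Since $\chi=m^{-2}$, this
proves Theorem~\ref{t:chi}, with $A_\chi=(\gamma/(\mathsf z\Pi_1))^\gamma$.

We insert $\xi=\chi^{1/\alpha}$ into \eqref{e:per}. This gives the formula for $c_H$
in Theorem~\ref{t:cH}, with $\alpha_H=\gamma\varrho/\alpha$ and
$A_H=\mathsf z^2\Pi_2A_\chi^{\varrho/\alpha}$. Since $\varrho+d=2\alpha/\gamma$,
\[
 \alpha_H=2-\frac{d\gamma}\alpha,\qquad
 A_HA_\chi^{d/\alpha}=\frac{\gamma^2\Pi_2}{\Pi_1^2},
\]
and the last expression is independent of $g$. For $n\ge4$, we have $c_H^*>0$ because
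$c_H\ge0$ and $A_H<0$. \qed

\subsection{Proof of Theorem~\ref{t:log}}

Let $\ep=0$, so that $\theta=\frac{n+2}{n+8}$. By Lemma~\ref{l:comp}(i,ii),
$\hbar_{j_m+i}$ and $\hbar^0_{j_m+i}$ tend to zero for each fixed $i$. By
\eqref{e:contr}, so do $Y_{j_m+i}$ and $Y^0_{j_m+i}$. Hence $R_0,R_1\to0$, by dominated
convergence.

For $m=0$, each factor $1+O(\delta)$ in \eqref{e:XPT} converges as $j\to\infty$.
Indeed, these factors are built from the absolutely convergent series in
\eqref{e:var} and $\sum_jO(E_j)$, and from the values of $\mathsf G$ and $\mathsf H$
at $\hbar_0$ and $\hbar_j^0$. By the first equality in \eqref{e:dX},
$\Xc^0_{j+1}-\Xc_j^0$ then has a positive limit. So $\Xc_j^0$, $P_j^0$ and $T_j^0$ are
asymptotic to positive multiples of $j$, $j^{-\theta}$ and $j^{1-2\theta}$.

By \eqref{e:split} and \eqref{e:t}, $t\sim Cm^2(\log m^{-2})^\theta$. This gives the
formula for $\chi$. By \eqref{e:split} and \eqref{e:tele},
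\[
 c_H=\sum_{1\le j<j_m}(C+o(1))\,j^{-2\theta}+C'+o(j_m^{1-2\theta})+o(1),
\]
with $C>0$, where $o(1)$ in the sum refers to $j\to\infty$. Since $j_m$ is asymptotic
to a multiple of $\log t^{-1}$, and $1-2\theta=\frac{4-n}{n+8}$, this gives the three
formulas for $c_H$. For $n>4$, the limit is positive by \eqref{e:unif2}. \qed

\end{document}
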